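\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\bQ}{\mathbf{Q}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
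\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{conj*}{Conjecture}
\newtheorem{theo}{Theorem}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{cor}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}

\begin{document}

\title{Dade's conjecture for the arithmetic defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dade's conjecture, McKay--Navarro conjecture, mass formula, Fargues--Fontaine curve}
\subjclass[2020]{20C15, 20C20, 11S20, 14G45}

\begin{abstract}
By counting branched covers of the Fargues--Fontaine curve we attach an integer, the arithmetic defect, to every irreducible character of a finite group and every prime. We prove the block-free forms of Dade's projective conjecture and of the McKay conjecture for this invariant, compatibly with group and Galois automorphisms. The proof covers all finite groups and does not use the classification. The arithmetic defect equals the usual defect for solvable groups. We conjecture, but do not prove, that it always does.
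\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Dade's conjecture}
Let $p$ be a prime and $G$ a finite group with $|G|_p=p^a$. The defect $d(\chi)$ of $\chi\in\Irr(G)$ is given by $p^{d(\chi)}=(|G|/\chi(1))_p$. We regard characters as having values in $\overline\Q\subset\overline\Q_p$. Then $\cH:=\Gal(\overline\Q_p/\Q_p)$ acts on them by the Galois automorphisms considered by Navarro \cite{Navarro}.

Fix a central $p$-subgroup $Z$ of $G$ and $\nu\in\Irr(Z)$. For a chain $\bQ=(Z=Q_0<\dots<Q_s)$ of $p$-subgroups put $|\bQ|=s$, and let $G_\bQ$ be its stabilizer. Let $\mathcal C(G,\nu)$ be the set of $G$-classes of pairs $(\bQ,\psi)$ with $\psi\in\Irr(G_\bQ\mid\nu)$. Summed over all blocks, Dade's projective conjecture \cite{Dade} and its refinements by automorphisms and Galois automorphisms (see \cite{Spaeth,Turull,Uno}) predict the following.

\begin{conj*}[Dade]
If $\tau\in\Aut(G)\times\cH$ fixes $(Z,\nu)$ and $p^j>|Z|$, then
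$$\sum_{\substack{(\bQ,\psi)\in\mathcal C(G,\nu)^\tau\\ d(\psi)=j}}(-1)^{|\bQ|}=0 .$$
\end{conj*}

Dade's conjecture was designed as a common source for the local-global counting conjectures, and several of these have since been proved with the classification of finite simple groups. Ruhstorfer proved the Alperin--McKay conjecture for $p=2$ \cite{Ruhstorfer}. Brauer's height zero conjecture \cite{MNST} and the McKay conjecture \cite{CS} followed, as did the McKay--Navarro conjecture for $p=2$ \cite{RS}. A recent preprint \cite{OAI} proves Alperin's weight conjecture without the classification. By Kn\"orr--Robinson \cite{KR}, that conjecture concerns the alternating sum in which defects are ignored. Dade's conjecture itself is known for $p$-solvable groups \cite{Robinson,Turull} and is reduced to a condition on quasi-simple groups \cite{Spaeth}, but it is open.

\subsection*{The arithmetic defect}
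We construct a canonical invariant of characters for which the above identity holds in every finite group. Let $F/\Q_p$ be a finite extension of degree $n$, and let $X_F$ be its adic Fargues--Fontaine curve. The fundamental group of $X_F$ is the absolute Galois group $G_F$. Let $\Pi_F$ be the fundamental group of $X_F$ with one classical point removed, and let $\partial\in\Pi_F$ generate an inertia group at that point.

\begin{theo}\label{A}
For every $\chi\in\Irr(G)$ there is an integer $\delta(\chi)\in\{0,\dots,a\}$ such that
$$\frac{\chi(1)}{|G|^2}\sum_{\rho\in\Hom(\Pi_F,G)}\chi(\rho(\partial))=p^{\,n\,\delta(\chi)}$$
whenever $F$ contains the $|G|$-th roots of unity. The function $\delta$ is invariant under group isomorphisms and under $\Gal(\overline\Q/\Q)$. If $G$ is solvable, then $\delta=d$.
\end{theo}

We call $\delta(\chi)$ the \emph{arithmetic defect} of $\chi$. Its definition involves no subgroup of $G$. Our main results show that its distribution is nevertheless determined $p$-locally.

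\begin{theo}\label{B}
Let $G$ be any finite group. If $\tau\in\Aut(G)\times\cH$ fixes $(Z,\nu)$ and $p^j>|Z|$, then
$$\sum_{\substack{(\bQ,\psi)\in\mathcal C(G,\nu)^\tau\\ \delta(\psi)=j}}(-1)^{|\bQ|}=0 .$$
\end{theo}

\begin{theo}\label{C}
Let $G$ be any finite group, $P$ a Sylow $p$-subgroup and $\tau\in\Aut(G)_P\times\cH$. Then
$$|\{\chi\in\Irr(G)^\tau\mid\delta(\chi)=a\}|=|\Irr_{p'}(\N_G(P))^\tau| .$$
\end{theo}

\subsection*{What remains open}
Theorems \ref{B} and \ref{C} do not prove the conjectures of Dade and McKay--Navarro as usually stated, and they say nothing about individual blocks. For the block-free statements the one missing step is the following.

\begin{conj}\label{D}
We have $\delta(\chi)=d(\chi)$ for every irreducible character of every finite group.
\end{conj}

Unlike the inductive conditions of \cite{NSV,Spaeth}, this concerns one character of one group. It asks for no bijection, no equivariance and no comparison of cohomology classes. Some evidence beyond solvable groups is given in Remark \ref{evidence}.

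\subsection*{A mass formula}
The bridge between $\delta$ and the $p$-local structure of $G$ is a formula for the number of Galois representations.

\begin{theo}\label{E}
Let $\Irr_F(G)$ be the set of irreducible characters with values in $F$. There are roots of unity $\varepsilon_F(\chi)\in F$, equal to $1$ if $F$ contains the $|G|$-th roots of unity, such that
$$\frac{|\Hom(G_F,G)|}{|G|}=\sum_{\chi\in\Irr_F(G)}\varepsilon_F(\chi)\,p^{\,n\,\delta(\chi)} .$$
\end{theo}

For abelian $G$ this amounts to Tate's duality and Euler characteristic formula. For $p$-groups a character formula is due to Yamagishi \cite{Yamagishi}, and Ben-Bassat--Gropper \cite{BG} derived it from an arithmetic field theory. Mass formulas weighted by conductors are studied in \cite{Kedlaya}.

If $\delta=d$, the power of $p$ in Theorem \ref{E} is the normalized absolute value $|\chi(1)/|G||_F$. In that form the formula becomes the Frobenius--Schur count of involutions for $F=\mathbb R$, and $\sum\chi(1)^2=|G|$ for $F=\mathbb C$.

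Theorems \ref{C} and \ref{E} also have consequences that do not mention $\delta$. First, the permutation character of $\Aut(G)_P\times\cH$ on $\Irr_{p'}(\N_G(P))$ is afforded by a subset of $\Irr(G)$. Second, if $F$ contains the $|G|$-th roots of unity, then $|\Hom(G_F,G)|/|G|$ is a polynomial in $p^n$ whose coefficients are non-negative integers with sum $|\Irr(G)|$. The coefficients are signed sums over solvable subgroups, so their non-negativity is in the spirit of \cite[Conjecture 2.5]{KLLS}.

\subsection*{Branched covers of the Fargues--Fontaine curve}
We show that covers of $X_F$ can be counted like covers of a Riemann surface. Their number is finite and does not change when branch points move. When branch points collide, their class sums multiply. This gives a formula of Frobenius type, as in the field theory of Dijkgraaf--Witten \cite{DW}, with one unknown constant for each character. A wreath product argument shows that these constants are exponential in $n$, and solvability of $G_F$ then forces them to be powers of $p^n$. Finally, wild inertia supplies a normal $p$-subgroup, which makes the chains cancel.

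The use of Frobenius' formula to turn a chain sum into a count of covers is also the starting point of \cite{OAI}, where the curve has genus one. Our proofs do not use the results of that paper. As a byproduct we obtain an analogue of Riemann's existence theorem.

\begin{cor}\label{F}
Let $U$ be the complement of $k\ge1$ classical points in $X_F$. Then $|\Hom(\pi_1(U),G)|=|G|^{k+1}\,|G|_p^{\,n}$ for every finite group $G$.
\end{cor}

\section*{Structure of the paper}
Section \ref{s1} proves a compactness theorem for torsors on families of discs. We apply it to local monodromy in Section \ref{s2} and to the finiteness of the number of covers in Section \ref{s3}. In Section \ref{s4} we count covers with weights in the center of the group algebra, and in Section \ref{s5} we study cyclic quotients. Section \ref{s6} constructs $\delta$ and proves Theorems \ref{A} and \ref{E}. Theorems \ref{B} and \ref{C} and Corollary \ref{F} are proved in Section \ref{s7}.

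\section{Torsors on families of discs}\label{s1}

\subsection{The Fargues--Fontaine curve}
A \emph{$p$-adic field} is a finite extension of $\Q_p$ inside $\overline\Q_p$. Let $F$ be one, with uniformizer $\pi$ and residue field $\mathbb F_q$. Homomorphisms of profinite groups are always continuous. Let $C$ be the completed algebraic closure of $\overline{\mathbb F}_p((u))$. An \emph{overfield} is a complete algebraically closed non-archimedean extension of $C$.

For an affinoid perfectoid space $S=\Spa(R,R^+)$ over $C$, let $W(R^+)$ denote the ramified Witt vectors over $\cO_F$. Put $Y_S=\Spa W(R^+)\setminus V(\pi[u])$ and $X_S=X_{S,F}=Y_S/\varphi$. We write $X_L$ if $S$ is given by an overfield $L$, and $X_F$ or $X$ for $X_{C,F}$. We use the following facts, see \cite{FF}, \cite[Sections II.1, II.2]{FS} and \cite[Section 13.5]{SW}.
\begin{enumerate}[label=(X\arabic*)]
\item For $E/F$ finite, $X_{S,E}=X_{S,F}\otimes_FE$. Finite \'etale covers of $X_L$ are equivalent to finite \'etale $F$-algebras.
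\item The classical points of $Y_L$ are the zeros of the elements $[y]+\pi w$ with $0<|y|<1$ and $w\in W(\cO_L)^\times$. Their residue fields $k(x)$ are algebraically closed. Line bundles on $X_L$ have an integer degree, and a classical point has degree one.
\item The map $y\mapsto t_F(y)=\sum_{i\in\mathbb Z}\pi^i[y^{q^{-i}}]$ is a bijection $R^{\circ\circ}\to H^0(X_S,\cO(1))$. A non-zero section of $\cO(1)$ on $X_L$ has a single simple zero. This identifies the $F$-lines in $H^0(X_L,\cO(1))$ with the classical points.
\end{enumerate}
A \emph{point} of an adic space $\cU$ will mean a point of rank one, and $|\cU|$ is the set of these with the Berkovich topology. Apart from rational subsets, open subspaces are those given by open subsets of $|\cU|$. The space $|X_S|$ is compact Hausdorff.

\subsection{Sequences of fields}\label{sequences}
Let $L_1,L_2,\dots$ be overfields. Put $R^+=\prod_i\cO_{L_i}$, $R=R^+[1/u]$ and $S=\Spa(R,R^+)$. The points of $S$ are the ultrafilters on $\mathbb N$. The letter $\omega$ will denote a non-principal ultrafilter, and ``almost all $i$'' refers to $\omega$. The residue field $L_\omega$ is the ring of bounded sequences modulo those tending to zero along $\omega$. It is a spherically complete overfield.

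Let $y,v\in R^{\circ\circ}$, $w\in W(R^+)^\times$ and $\xi=[y]+\pi w$. Let $D=D(\xi,v)$ and $\tilde D$ be the affinoid spaces obtained by inverting $[u]$ in
$$W(R^+)\langle T\rangle/(\xi-[v]T)\qquad\text{and}\qquad W(R^+)\langle T^{1/p^\infty}\rangle/(\xi-[v]T).$$
The element $\xi-[v]T$ of $W(R^+\langle T^{1/p^\infty}\rangle)$ is primitive of degree one. Hence $\tilde D$ is perfectoid, and its tilt is the perfectoid unit disc over $S$. For a rational subset $V\subset D$ with preimage $\tilde V$ we have
\begin{equation}\label{basis}
\cO(\tilde V)=\widehat{\bigoplus}_\alpha\,\cO(V)\,T^\alpha,\qquad\alpha\in\mathbb Z[1/p]\cap[0,1).
\end{equation}
Thus $D$ is sousperfectoid \cite[Section 6.3]{SW} and $\cO(V)$ is uniform.

A \emph{family} is an adic space $\cU$, with $|\cU|$ Hausdorff and mapping to $|S|$, which is locally an open subspace of the locus $|T|<1$, $p\neq0$ in some $D(\xi,v)$. Its fibres are written $\cU_i$ and $\cU_\omega$. The $\cU_i$ are open and closed in $\cU$. Taking $\xi=\pi$ and $v=u^{1/p^r}$ shows that every open subspace of $X_S$ is a family.

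\begin{lemma}\label{spread}
Let $\cU$ be a family and $K\subset|\cU|$ compact. Finite \'etale covers defined near $K_\omega$ in $\cU_\omega$, and their morphisms, extend to a neighbourhood of $K_\omega$ in $\cU$, uniquely after shrinking. Such a neighbourhood contains $K_i$ for almost all $i$.
\end{lemma}

\begin{proof}
On both spaces, finite \'etale covers form a stack whose stalk at a point is the category of finite \'etale algebras over the completed residue field \cite[Section 2.6]{KL}. These fields agree at points of $\cU_\omega$, so the two stacks have the same restriction to $K_\omega$. Since $K_\omega$ is compact, sections of this restriction are germs along $K_\omega$. Finally, the part of $K$ outside an open neighbourhood of $K_\omega$ has closed image in $|S|$, and this image misses $\omega$.
\end{proof}

\begin{lemma}\label{montel}
Let $\cU$ be a family.
\begin{enumerate}[label=(\alph*)]
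\item Every point $x$ of $\cU_\omega$ is the limit along $\omega$ of points $x_i\in\cU_i$. In particular, a function which vanishes on all $\cU_i$ is zero.
\item A uniformly bounded sequence of functions $b_i\in\cO(\cU_i)$ extends to a function on $\cU$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are local, so let $\cU\subset D$. For (a), lift $x$ to $\tilde D$ and tilt. As $L_\omega$ is spherically complete, we obtain the Gauss point of a disc with some center $b\in L_\omega$, $|b|<1$, and radius $r\in[0,1)$. Lift $b$ to a sequence $(b_i)\in R^+$. The Gauss points with center $b_i$ and radius $r$ converge to the given point, and we take their images in $D$.

For (b), choose a rational subset $V=\{|g_1|,\dots,|g_r|\le|g_0|\}$ of $\cU$ such that all inequalities are strict at a given point $x$. Put $T_j=g_j/g_0$. Since $\cO(V)$ is uniform, there is $e$ such that every $[u]^eb_i$ is represented on $V_i$ by a series in $W(\cO_{L_i})\langle T,T_1,\dots,T_r\rangle$. As $W(R^+)=\prod_iW(\cO_{L_i})$, these series form a single formal power series over $W(R^+)$. It converges wherever $|T|<1$ and all $|T_j|<1$, hence near $x$.
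\end{proof}

\subsection{The compactness theorem}

\begin{theorem}\label{compact}
Let $\cU$ be a family and $G$ a finite group. Restriction is an equivalence from $G$-torsors on $\cU$ to sequences of $G$-torsors on the fibres $\cU_i$.
\end{theorem}

\begin{proof}
Isomorphisms of torsors are sections of a finite \'etale cover. Locally its algebra has a basis, and a section is described by the values it gives to the basis elements. These values satisfy fixed monic equations, so they are bounded. By Lemma \ref{montel}, sections over the $\cU_i$ therefore extend uniquely. Hence restriction is fully faithful.

It remains to extend a sequence of torsors near a point $x\in\cU_\omega$. Choose a rational neighbourhood $V$ of $x$ and points $x_i\in V_i$ with limit $x$. Let $m=|G|$, let $A_i$ be the algebra of the $i$-th torsor over $\cO(V_i)$, and let $\tilde A_i=\widehat\bigoplus A_iT^\alpha$ be its base change to $\tilde V_i$. We use spectral norms, with $|[u]|$ fixed. As $\cO(\tilde V)$ is uniform, the coefficient maps in \eqref{basis} have norm at most a constant $c_0$.

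We claim that the coefficient maps $\tilde A_i\to A_i$ are bounded independently of $i$. Let $b$ be the coefficient of $T^\alpha$ in an element $\tilde b$ of norm at most $1$. Then $\Tr(b^k)$ is the coefficient of $T^\alpha$ in $\Tr(b^{k-1}\tilde b)$, so $\|\Tr(b^k)\|\le c_0\|b\|^{k-1}$. Let $c_1$ be the norm of $1/m!$ on $V$. Newton's identities give
$$\|b\|\le c_1\max_{1\le k\le m}\|\Tr(b^k)\|^{1/k}.$$
Together these inequalities yield $\|b\|\le c_0c_1^m$, as claimed.

By almost purity \cite[Theorem 5.5.9]{KL}, $\tilde A_i^\circ$ is almost finite \'etale over $\cO(\tilde V_i)^\circ$. So there are finitely many $\tilde b_j,\tilde b'_j\in\tilde A_i^\circ$ such that, for $g,h\in G$, the sum $\sum_jg(\tilde b_j)h(\tilde b'_j)$ is $[u]$ if $g=h$ and $0$ otherwise. By the Cauchy--Binet formula, some $m$ of the $\tilde b_j$ satisfy $|\det(g\tilde b_j)|\ge|[u]|^m$ at a point over $x_i$. Expand this determinant in the coefficients of the $T^\alpha$. We obtain $b_1,\dots,b_m\in A_i$ of norm at most $c_0c_1^m$ whose discriminant $\det(\Tr(b_jb_k))$ has absolute value at least $|[u]|^{2m}$ at $x_i$.

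By Lemma \ref{montel}(b), the functions $\Tr(b_j)$, $\Tr(b_j\,g(b_k))$ and $\Tr(b_jb_kb_l)$ extend to a neighbourhood of $x$. The extended discriminant is non-zero at $x$ by continuity, so we may assume that it is invertible. The $b_j$ then form a basis on each fibre. In this basis the unit, the multiplication and the action of $G$ are polynomials in the above traces and the inverse of the discriminant. The same expressions define a finite \'etale algebra with $G$-action near $x$, since all required identities hold by Lemma \ref{montel}(a). The locus where it is a torsor is open, closed and dense, so it is a torsor.
\end{proof}

The fibre at $\omega$ of this extension is called the \emph{limit} of the given torsors.

\section{Local monodromy}\label{s2}

\subsection{Rescaling}\label{rescale}
An \emph{equation} of a classical point $x\in X_L$ is an element $\xi=[y]+\pi w$ as in (X2), with $|u|^q\le|y|\le|u|$, which vanishes at a point above $x$. Normalize additive valuations by $\val(\pi)=1$. On the disc $\val(\xi)>1$ we have $\val[y]=1$, so this disc embeds in $X_L$. For $1\le r<r'\le\infty$, with $r$ and $r'$ integers or $r'=\infty$, put
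$$A(r,r')=\{r<\val(\xi)<r'\}.$$
We have $\cO_{k(x)}=W(\cO_L)/\xi$. So by Hensel's lemma an $F$-embedding of a $p$-adic field $E$ in $k(x)$ lifts to the functions on the disc $\val(\xi)>r$, where $r$ depends only on $E/F$.

Let $x_i\in X_{L_i}$ have equations $\xi_i$. The sequence $\xi=(\xi_i)$ gives an equation of the limit $x_\omega\in X_{L_\omega}$ of the $x_i$. Let $b_i$ be integers tending to infinity, and put $T=\xi_i/[y_i]^{b_i}$ on the $i$-th curve. For fixed $h$ and those $i$ with $b_i>h$, the discs $\val(T)>-h$ are the fibres of the open unit disc in $D(\xi,v)$, where $v_i=y_i^{b_i-h}$. Their union over all $h$ is a family $\mathcal A$. Since $v$ vanishes at $\omega$, the fibre $\mathcal A_\omega$ is the analytic affine line over $k(x_\omega)$.

On this fibre we can use the $p$-adic Riemann existence theorem.

\begin{theorem}[{L\"utkebohmert \cite{Lut}, see also \cite{Ramero}}]\label{RET}
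Let $U$ be a Zariski open subset of the affine line over a complete algebraically closed extension of $\Q_p$. Then analytification is an equivalence between the finite \'etale covers of $U$ and those of $U^{\mathrm{an}}$.
\end{theorem}

\subsection{Kummer torsors}
Let $m=|G|$. The \emph{root cover} of a subset of $A(1,\infty)$ is obtained by adjoining $\xi^{1/m}$, or equivalently $T^{1/m}$. A $G$-torsor is \emph{Kummer} if it is trivial on the root cover.

\begin{proposition}\label{kummer}
There is an integer $h_0$, depending only on $F$ and $G$, such that the following holds for all $L$, $x$ and $\xi$.
\begin{enumerate}[label=(\alph*)]
\item If $r\ge h_0$, the root cover of $A(r,r')$ is connected and Galois with group $\mu_m(k(x))$.
\item Every $G$-torsor on $A(r,r')$ is Kummer on $A(r+h_0,r'-h_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The roots of unity exist by Hensel's lemma. After adjoining all $p$-power roots of $T^{1/m}$ to the root cover, we obtain a perfectoid space whose tilt is a perfected annulus over $L$. This space is connected and surjects onto the root cover.

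(b) We claim that if $h$ is large and $b>h$, then every torsor on $A(b-h,b+h)$ is Kummer on $A(b-1,b+1)$. Otherwise there is a sequence of counterexamples with $h_i\to\infty$. Their annuli are the fibres of an open subfamily of $\mathcal A$ whose fibre at $\omega$ is $\mathbb G_m^{\mathrm{an}}$. The limit torsor exists by Theorem \ref{compact}, and it is Kummer by Theorem \ref{RET}. By Lemma \ref{spread}, almost all of the counterexamples are then Kummer on $-1\le\val(T)\le1$. This contradiction proves the claim.

By (a), trivializations on the root covers of $A(b-1,b+1)$ and $A(b,b+2)$ differ on the overlap by an element of $G$. They can therefore be adjusted successively and glued.
\end{proof}

By (a), Kummer torsors on such an annulus are equivalent to homomorphisms $\mu_m(k(x))\to G$, with morphisms given by conjugation. In particular, they and their morphisms continue uniquely to every larger annulus in $A(h_0,\infty)$.

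By (b), a torsor on a punctured neighbourhood of $x$ determines a conjugacy class of such homomorphisms, its \emph{monodromy} at $x$. The monodromy does not depend on $\xi$, since units have $m$-th roots near $x$. It is trivial if and only if the torsor extends over $x$.

\section{Finiteness of the number of covers}\label{s3}

For a tuple $\x$ of distinct classical points of $X_L$, let $\cT(\x)$ be the groupoid of $G$-torsors on $X_L\setminus\x$. This space is connected, so all automorphism groups are finite.

\begin{proposition}\label{limit}
Let $\x_i$ be $k$-tuples on $X_{L_i}$ whose limit $\x_\omega$ consists of distinct points. Then taking limits is an equivalence from the ultraproduct of the groupoids $\cT(\x_i)$ to $\cT(\x_\omega)$. It preserves monodromy and commutes with pushout along group homomorphisms.
\end{proposition}

\begin{proof}
Let $\xi_1,\dots,\xi_k$ be the sequences of equations of the points. Theorem \ref{compact}, applied to the complement of their zeros in $X_S$, defines the functor. It clearly commutes with pushout.

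Choose $r\ge2$ such that the discs $\val(\xi_j)\ge r$ are disjoint in the fibre at $\omega$. By compactness they are disjoint for almost all $i$. Put $b=r+h_0$. On these fibres every torsor is Kummer on the punctured discs $\val(\xi_j)>b$. Let $K$ be the complement in $|X_S|$ of the discs $\val(\xi_j)>b+2$, and $K^\circ$ the complement of the discs $\val(\xi_j)\ge b+2$. By unique continuation, for $s=\omega$ and almost all $s=i$, the groupoid $\cT(\x_s)$ is equivalent to that of the torsors on $K^\circ_s$ which are Kummer on the collars $b+1<\val(\xi_j)<b+2$.

The set $K$ is compact. By Lemma \ref{spread}, every object or morphism at $\omega$ extends to $K_i$ for almost all $i$, and two extensions agree for almost all $i$. The same holds for an isomorphism, on the closed collars, with the Kummer torsor of given monodromy. This proves the proposition.
\end{proof}

\begin{proposition}\label{finite}
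For overfields $L\subset L'$, base change $\cT(\x)\to\cT(\x_{L'})$ is an equivalence. Moreover, $\cT(\x)$ has only finitely many isomorphism classes.
\end{proposition}

\begin{proof}
Extending an algebraically closed base field does not change locally constant functions on a diamond \cite[Theorem 19.5]{Scholze}. Apply this to covers of open subsets of $Y_L^\diamond=\operatorname{Spd}L\times\operatorname{Spd}F$. It follows that base change is fully faithful.

Let $\cP\in\cT(\x_{L'})$. The space $\Spa(L',\cO_{L'})$ is a cofiltered limit of connected affinoid open subsets $S_0$ of finite-dimensional perfectoid polydiscs over $L$. Indeed, one takes the neighbourhoods of the points defined by finite subsets of $\cO_{L'}$. Finite \'etale covers of spatial diamonds commute with such limits \cite[Proposition 11.23]{Scholze}. Hence the restriction of $\cP$ to the complement of small open discs around $\x$, together with its Kummer trivializations on the collars, descends to some $S_0$. By continuation we obtain a torsor $\cQ_s\in\cT(\x_{L_s})$ for each geometric point $s\colon\Spa L_s\to S_0$, and $\cP$ is one of them.

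Choose an $L$-rational point $s_0$ of $S_0$, and consider the property that $\cQ_s$ is isomorphic to the base change of $\cQ_{s_0}$. By full faithfulness it depends only on the image of $s$ in $|S_0|$. A sequence $s_i$ converging to $s$ defines a map $S\to S_0$, with $S$ as in \S\ref{sequences}, which sends $\omega$ to $s$. So the limit of the $\cQ_{s_i}$ is a base change of $\cQ_s$. By Proposition \ref{limit}, the property holds at $s$ if and only if it holds at almost all $s_i$. It is therefore constant along paths. As $|S_0|$ is path connected \cite[Theorem 3.2.1]{Berkovich}, $\cP$ is defined over $L$.

Finally, suppose that $\cP_1,\cP_2,\dots\in\cT(\x)$ are pairwise non-isomorphic. Their limit is the base change of some $\cP\in\cT(\x)$. By Proposition \ref{limit} we get $\cP_i\cong\cP$ for almost all $i$, a contradiction.
\end{proof}

\section{Counting covers}\label{s4}

\subsection{Forms}
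Fix compatible primitive roots of unity $\zeta_m\in\overline\Q$, and let $\kappa$ be the cyclotomic character. We identify an element $z=\sum z(g)g$ of the center $\cZ(G)$ of $\overline\Q G$ with the class function $g\mapsto z(g)$. Let $e_\chi\in\cZ(G)$ be the idempotent of $\chi\in\Irr(G)$.

\begin{definition}
A \emph{form} of $G$ over $F$ is an exact sequence $1\to G\to\hat G\to\Gamma\to1$, where $\Gamma=\Gal(E/F)$ for a $p$-adic field $E$ containing $\zeta_{|G|}$. We identify a form with its pullback to any larger $E$. The \emph{trivial form} is $G\times\Gamma$.
\end{definition}

A form can be restricted to any finite extension of $F$, and some restriction is trivial. The group $\Gamma$ acts on class functions by ${}^\gamma z(g)=z(\hat\gamma^{-1}g^{\kappa(\gamma)}\hat\gamma)$, where $\hat\gamma$ lifts $\gamma$. This action permutes $\Irr(G)$, and ${}^\gamma e_\chi$ is the idempotent of ${}^\gamma\chi$. The word \emph{fixed} refers to this action. For the trivial form the fixed characters are those in $\Irr_F(G)$.

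A \emph{configuration} is a tuple $\x=(x_1,\dots,x_k)$ of classical points of $X_E$ with distinct images in $X=X_F$. Let $U\subset X$ be the complement of these images. A \emph{cover branched in $\x$} is a $\hat G$-torsor $\cP$ on $U$ with an isomorphism of $\Gamma$-torsors $\cP/G\cong U\otimes_FE$. Groups act on the left on functions. Evaluating the monodromy of the $G$-torsor $\cP\to U\otimes_FE$ at $\zeta_{|G|}$ gives an element $g_j\in G$ for each $x_j$, well defined up to conjugacy. For $z_1,\dots,z_k\in\cZ(G)$ put
$$\Lambda(\x;z_1,\dots,z_k)=\sum_{\cP}\frac{z_1(g_1)\cdots z_k(g_k)}{|\Aut\cP|}.$$
The sum runs over isomorphism classes and is finite by Proposition \ref{finite}.

The monodromy element at $\gamma x_j$ is $\hat\gamma g_j^{1/\kappa(\gamma)}\hat\gamma^{-1}$. Hence
\begin{equation}\label{twist}
\Lambda\text{ is unchanged if }(x_j,z_j)\text{ is replaced by }(\gamma x_j,{}^\gamma z_j)\text{ for a single }j.
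\end{equation}
Call a homomorphism from $G_F$ or $\Pi_F$ to $\hat G$ a \emph{lift} if it induces the natural map to $\Gamma$. For $k=1$, with $\partial$ normalized by $x$ and the $\zeta_m$, we have
\begin{equation}\label{lifts}
\Lambda(x;z)=\frac1{|G|}\sum_{\text{lifts }\rho\colon\Pi_F\to\hat G}z(\rho(\partial)).
\end{equation}
By (X1), $G_F$ is the quotient of $\Pi_F$ by the closed normal subgroup generated by $\partial$. So $|G|\Lambda(x;1)$ is the number of lifts $G_F\to\hat G$.

\subsection{Moving the branch points}

\begin{proposition}\label{move}
The number $\Lambda(\x;z_1,\dots,z_k)$ does not depend on $\x$.
\end{proposition}

\begin{proof}
It suffices to move one point, say $x_1$. For a point $s\ne0$ of the open Berkovich unit disc over $C$, let $L_s$ be a completed algebraic closure of its residue field and $y_s\in L_s$ the value of the coordinate. Let $x(s)\in X_{L_s,E}$ be the zero of $t_E(y_s)$. By (X3), every classical point of $X_E$ arises from a $C$-rational $s$. Also by (X3), if $x(s)$ is $\Gamma$-conjugate to one of $x_2,\dots,x_k$, then $s$ is $C$-rational. So the set $\Omega$ of those $s$ for which $(x(s),x_2,\dots,x_k)$ is a configuration is a disc with some $C$-rational points removed. It is therefore path connected.

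Let $s_i\to s$ in $\Omega$, and take $L_i=L_{s_i}$ in \S\ref{sequences}. Then $y=(y_{s_i})$ lies in $R^{\circ\circ}$, and $L_s$ embeds in $L_\omega$ with $y_s\mapsto y$. The section $t_E(y)$ vanishes at the limit of the $x(s_i)$, so this limit is the base change of $x(s)$. By Propositions \ref{limit} and \ref{finite}, $\Lambda$ takes the same value at $s$ and at almost all $s_i$. It is thus constant along paths in $\Omega$.
\end{proof}

From now on we omit $\x$ from the notation.

\subsection{Colliding branch points}

\begin{proposition}\label{fusion}
We have $\Lambda(z_1,\dots,z_k)=\Lambda(z_1\cdots z_k)$.
\end{proposition}

\begin{proof}
Let $x\in X_E$ be a classical point, and $\xi=[y]+\pi w$ an equation of its image in $X$. We identify a small disc around the image with the sheet through $x$. On this disc a cover is just a $G$-torsor. For a large integer $b$ put $T=\xi/[y]^b$, and let $\x_b$ consist of the points $T=1,\dots,T=k$. They are classical, with equations $\xi-j[y]^b$.

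Let $\mathcal B$ be the groupoid of $G$-torsors on $\mathbb A^1\setminus\{1,\dots,k\}$ over $\overline\Q_p$. It has finitely many isomorphism classes. Choose a $p$-adic field $E'\supset E$ over which representatives, their morphisms, and Kummer trivializations near $1,\dots,k,\infty$ are defined. Embed $E'$ in the functions on a small disc around $x$. Then we can pull back $\mathcal B$ along $T$.

Choose $h$ so large that the objects of $\mathcal B$ are Kummer on $\val(T)<-h$ and on the punctured discs $\val(T-j)>h$. By Proposition \ref{kummer} we may assume two further properties. Every cover branched in $x$ is Kummer on $A(h,\infty)$. For all large $b$, every cover branched in $\x_b$ is Kummer on the punctured discs $\val(T-j)>h$ and on the neck $A(h,b-h)$. Put
$$V_b=\{\val(T)>-h-1,\ \ \val(T-j)<h+1\text{ for all }j\}\subset X.$$
These are the fibres of an open subfamily $V$ of the family $\mathcal A$ of \S\ref{rescale}, indexed by $b$. We claim that for almost all $b$:
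\begin{enumerate}[label=(\roman*)]
\item every cover branched in $\x_b$ is isomorphic on $V_b$ to the pullback of an object of $\mathcal B$;
\item pullback from $\mathcal B$ to $V_b$ is fully faithful.
\end{enumerate}
A sequence of counterexamples to (i) has a limit on the analytic space $\mathbb A^1\setminus\{1,\dots,k\}$. This limit comes from $\mathcal B$ by Theorem \ref{RET}, and Lemma \ref{spread} gives a contradiction.

Faithfulness in (ii) is clear. A sequence of morphisms on the $V_b$ has a limit on $V_\omega$. The limit continues across the $k+1$ collars of $V_\omega$, so it comes from a morphism in $\mathcal B$. By Lemma \ref{spread}, almost all of the given morphisms agree with this one on the compact set $\val(T)\ge-h-\frac12$, $\val(T-j)\le h+\frac12$. As the collars are connected, they agree on $V_b$. This proves (ii).

Fix such a $b$. By cutting and gluing along the neck, covers branched in $\x_b$ are equivalent to triples consisting of a cover $\cP$ branched in $x$, an object $\cQ$ of $\mathcal B$, and an isomorphism of their Kummer torsors on the neck. Suppose that $\cP$ has monodromy $g$. By the classical Riemann existence theorem, the possible $\cQ$ with such an isomorphism have no automorphisms and correspond to the tuples $(g_1,\dots,g_k)$ with product $g$. Their total weight is $\sum z_1(g_1)\cdots z_k(g_k)=(z_1\cdots z_k)(g)$.
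\end{proof}

For $\chi\in\Irr(G)$ we now put $c(\chi)=c_F(\chi):=\Lambda(e_\chi)$. This number depends on the form.

\begin{corollary}\label{support}
If $\chi$ is not fixed, then $c(\chi)=0$. The number of lifts $G_F\to\hat G$ is $|G|\sum c(\chi)$, where $\chi$ runs over the fixed characters.
\end{corollary}

\begin{proof}
By Propositions \ref{move} and \ref{fusion} and by \eqref{twist}, for every $\gamma\in\Gamma$ we have
$$c(\chi)=\Lambda(e_\chi,e_\chi)=\Lambda(e_\chi,{}^\gamma e_\chi)=\Lambda(e_\chi\cdot{}^\gamma e_\chi).$$
This vanishes if ${}^\gamma\chi\neq\chi$. The second statement follows from $1=\sum e_\chi$.
\end{proof}

\section{Cyclic quotients}\label{s5}

\subsection{Equidistribution}
Let $\ell$ be a prime with $\mu_\ell\subset F$, and let $\phi\colon\hat G\to\mu_\ell$ be a homomorphism which is non-trivial on $G$. A $\mu_\ell$-torsor with monodromies $\zeta_\ell^{a_j}$ at points $x_j$ gives a line bundle whose $\ell$-th power is $\cO(-\sum a_jx_j)$. So $\ell$ divides $\sum a_j$, by (X2). If $\cP$ is a cover with a single branch point, then $\phi_*\cP$ is therefore unramified. By (X1) it is the torsor $X_\beta$ of $\ell$-th roots of a unique $\beta\in F^\times/F^{\times\ell}$. We split the sum $\Lambda(z)=\sum_\beta\Lambda_\beta(z)$ accordingly.

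\begin{proposition}\label{equi}
Let $N=G\cap\ker\phi$, and let $\chi\in\Irr(G)$ be a fixed character whose restriction $\theta$ to $N$ is irreducible. Then $\Lambda_\beta(e_\theta)$ does not depend on $\beta$.
\end{proposition}

\begin{proof}
Let $z_\pm$ be the part of $\ell e_\chi$ supported on the coset $G\cap\phi^{-1}(\zeta_\ell^{\pm1})$. Both elements are fixed, as $\mu_\ell\subset F$. In the representation with character $\chi\phi^j$ they act as $\zeta_\ell^{\pm j}$, and in all other irreducible representations they act as zero. Hence $z_+z_-=e_\theta$.

Let $t_+,t_-\in H^0(X,\cO(1))$ be linearly independent. Consider covers branched at their zeros, with weights $z_+$ and $z_-$. By \eqref{twist} it does not matter how the zeros are lifted to $X_E$. Let $\lambda(t_+,t_-)$ be the total weight of those covers for which $\phi_*\cP$ is the torsor of $\ell$-th roots of $t_+/t_-$.

Now let $t_+=t_F(y_s)$ vary over the open disc with the $C$-rational points of $Ft_-$ removed. The roots of $t_F(y)/t_-$ form a torsor on the punctured curve $X_S$, so this torsor is the limit of its fibres. The proof of Proposition \ref{move} thus shows that $\lambda(t_+,t_-)$ does not depend on $t_+$. In particular $\lambda(bt_+,t_-)=\lambda(t_+,t_-)$ for $b\in F^\times$.

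Choose the two zeros as in the proof of Proposition \ref{fusion}, for both $\hat G$ and $\mu_\ell$. By (X1), the $\mu_\ell$-torsors with monodromy $(\zeta_\ell,\zeta_\ell^{-1})$ are exactly those given by the functions $bt_+/t_-$. Cutting along the neck commutes with $\phi_*$. It matches these torsors bijectively with the $X_\beta$, because the $\mu_\ell$-torsor on $\mathbb A^1\setminus\{1,2\}$ with this monodromy is unique. The computation at the end of that proof shows that $\lambda(bt_+,t_-)=\Lambda_\beta(z_+z_-)$ for the matching $\beta$. The claim follows.
\end{proof}

Each $X_\beta$ has $\ell$ automorphisms. So $\ell\Lambda_\beta$ counts covers $\cP$ together with an isomorphism $\phi_*\cP\cong X_\beta$.

\subsection{Extending the field}

\begin{proposition}\label{mult}
Let $\chi$ be a fixed character of a form over $F$, and let $F'/F$ be finite.
\begin{enumerate}[label=(\alph*)]
\item If $F'/F$ is cyclic of prime degree $\ell$ and $\mu_\ell\subset F$, then $c_{F'}(\chi)=c_F(\chi)^\ell$.
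\item In general, $c_{F'}(\chi)^r=c_F(\chi)^{r[F':F]}$ for some $r\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) After enlarging $E$, the group $(\hat G\times_\Gamma\dots\times_\Gamma\hat G)\rtimes\mu_\ell$, with $\ell$ factors, is a form of $G\wr\mu_\ell$. Let $\phi$ be its projection to $\mu_\ell$. The character $\theta=\chi\otimes\dots\otimes\chi$ of $G^\ell$ has a canonical extension to $G\wr\mu_\ell$, in which $\mu_\ell$ permutes the tensor factors. This extension is fixed, so Proposition \ref{equi} applies.

A cover $\cP$ for this form with an isomorphism $\phi_*\cP\cong X_\beta$ is the same as a cover of $X_\beta$ for the form $\hat G$, branched at the $\ell$ points above the branch point. Indeed, $\cP$ is the fibre product of the $\ell$ conjugates of the latter over $X_\beta\otimes_FE$. Under this equivalence the weight $e_\theta$ becomes the weight $e_\chi$ at each of the $\ell$ points. Since $e_\chi$ is fixed, it does not matter how these points are lifted.

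For $\beta=1$ the curve $X_\beta$ consists of $\ell$ copies of $X$, so $\ell\Lambda_1(e_\theta)=c_F(\chi)^\ell$. If $F'=F(\beta^{1/\ell})$, then $X_\beta=X_{F'}$, and Proposition \ref{fusion} gives $\ell\Lambda_\beta(e_\theta)=c_{F'}(\chi)$. This proves (a).

(b) Call an extension good if (b) holds for all forms and fixed characters. Towers of good extensions are good. If $F\subset F'\subset F''$ and both $F''/F$ and $F''/F'$ are good, then so is $F'/F$. As $G_F$ is prosolvable, it suffices to treat cyclic extensions of prime degree $\ell$, and we use induction on $\ell$. The extensions $F(\mu_\ell)/F$ and $F'(\mu_\ell)/F'$ are towers of cyclic extensions of smaller prime degree, so they are good. The extension $F'(\mu_\ell)/F(\mu_\ell)$ is good by (a).
\end{proof}

\subsection{Solvable groups}

\begin{proposition}\label{solvable}
Let $\zeta_{|G|}\in F$, $n=[F:\Q_p]$, and take trivial forms. If $G$ is solvable, then $c(\chi)=p^{nd(\chi)}$ for all $\chi\in\Irr(G)$.
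\end{proposition}

\begin{proof}
This is clear for $G=1$. Otherwise let $\phi\colon G\to\mu_\ell$ be surjective with kernel $N$, and let $\theta\in\Irr(N)$ lie under $\chi$. The functional $\ell\Lambda_1$ counts covers for the trivial form of $N$. By induction, $c(\theta)=p^{nd(\theta)}$.

Suppose first that $\chi$ extends $\theta$. Only monodromy in $N$ occurs, and the part of $e_\chi$ supported on $N$ is $e_\theta/\ell$. Proposition \ref{equi} gives
$$c(\chi)=\frac1\ell\Lambda(e_\theta)=\frac{|F^\times/F^{\times\ell}|}{\ell^2}\,c(\theta).$$
The last fraction is $p^n$ if $\ell=p$ and $1$ otherwise, so $c(\chi)=p^{nd(\chi)}$.

Suppose now that $\chi$ is induced from $\theta$. Then $d(\chi)=d(\theta)$, and $e_\chi$ is the sum of the idempotents of the $\ell$ conjugates of $\theta$. Hence $\Lambda_1(e_\chi)=c(\theta)$. For $\beta\ne1$, the functional $\ell\Lambda_\beta$ counts covers for the form $1\to N\to G\to\Gal(F(\beta^{1/\ell})/F)\to1$. No conjugate of $\theta$ is fixed for this form, so $\Lambda_\beta(e_\chi)=0$ by Corollary \ref{support}. Thus $c(\chi)=c(\theta)$.
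\end{proof}

\section{The arithmetic defect}\label{s6}

\begin{lemma}\label{poly}
There is $M_G\in\Q[t]$ of degree at most $a$, with $M_G(1)=|\Irr(G)|$, such that $|\Hom(G_F,G)|=|G|\,M_G(p^{[F:\Q_p]})$ whenever $\zeta_{|G|}\in F$.
\end{lemma}

\begin{proof}
By M\"obius inversion there are integers $a_H$, indexed by the solvable subgroups of $G$, such that $\sum_{H\ge K}a_H=1$ for every solvable $K\le G$. Then $|\Hom(\Delta,G)|=\sum_Ha_H|\Hom(\Delta,H)|$ for every prosolvable group $\Delta$. Put
$$M_G(t)=\frac1{|G|}\sum_Ha_H|H|\sum_{\psi\in\Irr(H)}t^{d(\psi)}.$$
Taking $\Delta=G_F$ gives the required formula, by Corollary \ref{support} and Proposition \ref{solvable}. Taking $\Delta=\hat{\mathbb Z}^2$ gives the value at $1$, since $H$ has $|H||\Irr(H)|$ commuting pairs.
\end{proof}

\begin{theorem}\label{delta}
There is a unique function $\delta\colon\Irr(G)\to\{0,\dots,a\}$ with the following property. For every form of $G$ over a $p$-adic field $F$ and every fixed character $\chi$, the number $c_F(\chi)$ is $p^{[F:\Q_p]\delta(\chi)}$ times a root of unity. Moreover, $M_G(t)=\sum_\chi t^{\delta(\chi)}$.
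\end{theorem}

\begin{proof}
Write $M_G=\sum m_jt^j$ and put $R=|\Irr(G)|+a+1$. Let $F_0$, of degree $n_0$, contain $\zeta_{|G|}$ and $\zeta_{R!}$, and take the trivial form. For $1\le r\le R$ there is a tower of cyclic extensions of prime degree over $F_0$ with total degree $r$. Corollary \ref{support}, Proposition \ref{mult}(a) and Lemma \ref{poly} give
$$\sum_{\chi\in\Irr(G)}c_{F_0}(\chi)^r=\sum_{j=0}^am_j\,(p^{n_0j})^r\qquad(1\le r\le R).$$
At most $R$ distinct non-zero numbers are raised to the $r$-th power here. By the Vandermonde determinant, the non-zero $c_{F_0}(\chi)$ are therefore the numbers $p^{n_0j}$, with multiplicities $m_j$. Since $\sum m_j=|\Irr(G)|$, no $c_{F_0}(\chi)$ is zero. Define $\delta$ by $c_{F_0}(\chi)=p^{n_0\delta(\chi)}$.

Given any form over $F$, choose $F'\supset FF_0$ over which it is trivial. Now apply Proposition \ref{mult}(b) to $F'/F_0$ and to $F'/F$.
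\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{E}]
Take the trivial form and write $c_F(\chi)=\varepsilon_F(\chi)p^{n\delta(\chi)}$. Since $\Lambda$ is rational on class sums, we have $\sigma(c_F(\chi))=c_F(\sigma\circ\chi)$ for $\sigma\in\Gal(\overline\Q/\Q)$. So $\delta$ is Galois invariant, and $\varepsilon_F(\chi)\in\Q(\chi)\subset F$ for $\chi\in\Irr_F(G)$. Corollary \ref{support} gives the formula of Theorem \ref{E}.

If $\zeta_{|G|}\in F$, then $\sum\varepsilon_F(\chi)p^{n\delta(\chi)}=M_G(p^n)=\sum p^{n\delta(\chi)}$. This forces all $\varepsilon_F(\chi)=1$. By \eqref{lifts}, the left side of the formula in Theorem \ref{A} is $c_F(\bar\chi)=p^{n\delta(\chi)}$. Replacing $\partial$ by another generator only replaces $\chi$ by a Galois conjugate. Invariance under isomorphisms is clear, and the solvable case is Proposition \ref{solvable}.
\end{proof}

\section{Proof of the main theorems}\label{s7}

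\subsection{Choice of the fields}
Write $\tau=(\alpha,\sigma)$. The group $\Gal(\Q_p^{\mathrm{ur}}(\zeta_{|G|})/\Q_p)$ is $\hat{\mathbb Z}\times(\mathbb Z/p^a)^\times$. Choose an element $\gamma$ of it which agrees with $\sigma$ on $\zeta_{|G|}$ and whose first component is a positive integer. Then $\gamma$ has order divisible by that of $\alpha$ on some finite subextension $E$ containing $\zeta_{|G|}$. Put $F=E^\gamma$ and $\Gamma=\Gal(E/F)=\langle\gamma\rangle$. Let $\hat G=G\rtimes\Gamma$, with $\gamma$ acting as $\alpha$. The fixed characters of this form are those fixed by $\tau$.

For a prime $\ell$ dividing $|\mu(F)|$, every $p$-adic field $F'\supset F$ has at least two cyclic extensions of degree $\ell$. At most one of them lies in the cyclic extension $EF'$. So for each $r\geq1$ there is a tower $F_r/F$ of such extensions, of degree $|\mu(F)|^r$ and linearly disjoint from $E$. Put $n_r=[F_r:\Q_p]$.

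Every subgroup $\hat H\le\hat G$ mapping onto $\Gamma$ is a form of $H=\hat H\cap G$, over $F$ and over each $F_r$.

\begin{lemma}\label{phase}
For each such form and each fixed $\psi\in\Irr(H)$ we have $c_{F_r}(\psi)=p^{n_r\delta(\psi)}$.
\end{lemma}

\begin{proof}
As $\Gamma$ is abelian, conjugation by an element of $\hat H$ is an automorphism of the form, and so it preserves $c_F$. If $\eta\in G_F$, then $\eta\circ\psi$ is $\hat H$-conjugate to $\psi$, because $\psi$ is fixed. Hence $\eta(c_F(\psi))=c_F(\eta\circ\psi)=c_F(\psi)$. So the root of unity in Theorem \ref{delta} lies in $\mu(F)$, and Proposition \ref{mult}(a) gives the claim.
\end{proof}

Let $W_r$ be the wild inertia group of $EF_r$. It is a normal pro-$p$ subgroup of $G_{F_r}$ which maps trivially to $\Gamma$. The quotient $G_{F_r}/W_r$ is topologically generated by three elements, and $G_{F_r}$ itself by $n_r+2$ elements \cite[Theorem 7.4.1]{NSW}.

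\subsection{Dade's conjecture}

\begin{proof}[Proof of Theorem \ref{B}]
Consider the polynomial
$$f(t)=\sum_{(\bQ,\psi)\in\mathcal C(G,\nu)^\tau}(-1)^{|\bQ|}t^{\delta(\psi)}.$$
The class of $(\bQ,\psi)$ is fixed by $\tau$ exactly when the stabilizer $\hat G_\bQ$ maps onto $\Gamma$ and $\psi$ is fixed for this form. In $\cZ(G_\bQ)$ the idempotent $e_\nu$ is the sum of the $e_\psi$ with $\psi$ over $\nu$. Apply Corollary \ref{support}, Lemma \ref{phase} and \eqref{lifts} to all the $\hat G_\bQ$. This gives
$$f(p^{n_r})=\frac1{|G|}\sum_{\text{lifts }\rho\colon\Pi_{F_r}\to\hat G}e_\nu(\rho(\partial))\sum_{\bQ\,:\ \im\rho\,\le\,\hat G_\bQ}(-1)^{|\bQ|}.$$
Only lifts with $\rho(\partial)\in Z$ contribute. Such a lift induces $\bar\rho\colon G_{F_r}\to\hat G/Z$. Define $Q$ by $Q/Z=\bar\rho(W_r)$. It is a $p$-subgroup of $G$ which is normal in $Z\im\rho$.

Suppose that $Q>Z$, and consider the poset of those $p$-subgroups $Q'>Z$ of $G$ which are normalized by $\im\rho$. It is contractible by $Q'\le Q'Q\ge Q$. The inner sum is minus its reduced Euler characteristic, and so it vanishes.

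If $Q=Z$, there are at most $|\hat G|^3$ possibilities for $\bar\rho$. Two lifts with the same $\bar\rho$ and the same value at $\partial$ differ by a cocycle $G_{F_r}\to Z$. There are at most $|Z|^{n_r+2}$ such cocycles.

Therefore $f(p^{n_r})=O(|Z|^{n_r})$ as $r\to\infty$. So the coefficient of $t^j$ in $f$ vanishes when $p^j>|Z|$.
\end{proof}

\subsection{The McKay--Navarro conjecture}

\begin{proof}[Proof of Theorem \ref{C}]
All subgroups $\hat H,\hat K$ below are assumed to map onto $\Gamma$. Put
$$f(\hat H)=\lim_{r\to\infty}p^{-an_r}\,|\{\text{lifts }G_{F_r}\to\hat H\}|.$$
By Corollary \ref{support} and Lemma \ref{phase}, $f(\hat H)/|H|$ is the number of fixed $\psi\in\Irr(H)$ with $\delta(\psi)=a$.

For a $p$-subgroup $Q$, at most $|\hat G|^3|Q|^{n_r+2}$ lifts $\rho$ satisfy $\rho(W_r)=Q$. So only those $\rho$ for which $\rho(W_r)$ is a Sylow subgroup of $G$ contribute to the limit. Let $N=\N_G(P)$ and $\hat N=\N_{\hat G}(P)$. Since the Sylow subgroups are conjugate, we obtain $f(\hat G)/|G|=f(\hat N)/|N|$.

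For $P\le\hat H\le\hat N$ put $f'(\hat H)=|H|\,|\Irr_{p'}(H)^\Gamma|$. It remains to show that $f(\hat N)=f'(\hat N)$. By Theorem \ref{A}, the functions $f$ and $f'$ agree on solvable $\hat H$.

We have $\Irr_{p'}(H)=\Irr(H/P')$. By Brauer's permutation lemma, $f'(\hat H)/|P'|$ is thus the number of pairs $(g,h)\in H/P'\times\hat H/P'$ such that $h$ maps to $\gamma$ and $hgh^{-1}=g^{\kappa(\gamma)}$. Sort these pairs by the solvable group $P\langle g,h\rangle$, and sort the lifts $\rho$ by the solvable group $P\im\rho$. This expresses both $f(\hat H)$ and $f'(\hat H)$ as sums, over the solvable $\hat K$ with $P\le\hat K\le\hat H$, of terms depending only on $\hat K$. By M\"obius inversion these terms agree. Hence $f(\hat N)=f'(\hat N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{F}]
Take the trivial form. From $|e_\chi(g)|\le\chi(1)^2/|G|$ we get $|c_F(\chi)|\le\chi(1)^2c_F(1_G)$ for all $F$. Letting $n$ grow gives $\delta(\chi)\le\delta(1_G)$. So $\delta(1_G)=a$ by Theorem \ref{C}, and $c_F(1_G)=p^{na}$ because this number is positive. Put $z=\sum_{g\in G}g$. By Proposition \ref{fusion}, the required number is $|G|\Lambda(z^k)=|G|^{k+1}p^{na}$.
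\end{proof}

\begin{remark}\label{evidence}
We record some evidence for Conjecture \ref{D}.

(a) In every finite group, $\delta$ and $d$ take their largest value $a$ equally often. This follows from Theorem \ref{C} and the McKay conjecture \cite{CS}.

(b) They also take the value $0$ equally often. Indeed, if $O_p(H)\ne1$, then we may use only solvable subgroups containing $O_p(H)$ in the proof of Lemma \ref{poly}, and so $M_H(0)=0$. Theorem \ref{B} with $Z=1$ then gives $M_G(0)=\sum(-1)^{|\bQ|}|\Irr(G_\bQ)|$, summed over classes of chains. By \cite{KR} and \cite{OAI}, this is the number of characters of defect zero.

(c) By Krasner's formula \cite{Krasner}, the numbers of subfields of $\overline\Q_2$ of degree $1,\dots,6$ over $\Q_2$ are $1,7,4,107,6,124$. It follows that $|\Hom(G_{\Q_2},S_m)|/m!$ is $40$ for $m=5$ and $145$ for $m=6$. In both cases this equals $\sum_{\chi\in\Irr(S_m)}2^{d(\chi)}$.
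\end{remark}

\end{document}
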